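\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Span}{span}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title{A proof of Frankl's conjecture on antichains of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of subsets of $[m]$ has \textit{VC-dimension} at most $d$ if its incidence matrix avoids the configuration $K_{d+1}$, which consists of all $(0,1)$-columns on $d+1$ rows. Frankl conjectured in 1989 that, for $m\geq 2d$, an antichain of VC-dimension at most $d$ has at most $\binom md$ members. This was known for $d\leq3$, and was recently proved when $m$ is exponentially large in $d$. We prove the conjecture for all $m\geq2d$, and show that $\binom{[m]}{d}$ and $\binom{[m]}{m-d}$ are the only extremal families. The proof starts from a choice of one missing column on each unshattered set of rows. We read these missing columns as implications between linear conditions on vector-valued weights, and bound the dimension of the solution space using flows in a directed graph.
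\end{abstract}

\section{Introduction}
Let $\F$ be a family of subsets of $[m]=\{1,\ldots,m\}$. We call $\F$ an \textit{antichain} if none of its members is a proper subset of another. The simplest examples are the \textit{complete levels} $\binom{[m]}{k}$. A set $S\subseteq[m]$ is \textit{shattered} by $\F$ if every subset of $S$ has the form $A\cap S$ with $A\in\F$. We write $\sh(\F)$ for the collection of shattered sets, and the largest size of a set in $\sh(\F)$ is the \textit{VC-dimension} of $\F$.

In the language of forbidden configurations \cite{survey}, $\F$ is an $m$-rowed $(0,1)$-matrix with one column for each member. Its VC-dimension is at most $d$ exactly when no submatrix is a row and column permutation of $K_{d+1}$, the matrix of all $2^{d+1}$ columns on $d+1$ rows. The subject begins with the following theorem of Sauer, of Perles and Shelah, and of Vapnik and Chervonenkis.

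\begin{thm}[\cite{Sauer,Shelah,VC}]\label{sauer}
If $\F\subseteq2^{[m]}$ has VC-dimension at most $d$, then $|\F|\leq\sum_{j=0}^d\binom mj$.
\end{thm}

For antichains, the classical bound is Sperner's Theorem \cite{Sperner}, which gives $|\F|\leq\binom{m}{\lfloor m/2\rfloor}$. Frankl proposed that when both restrictions are imposed, only the top term in Theorem \ref{sauer} survives.

\begin{conj}[\cite{Frankl}]\label{conj}
Let $d\geq1$ and $m\geq2d$. If $\F\subseteq2^{[m]}$ is an antichain of VC-dimension at most $d$, then $|\F|\leq\binom md$.
\end{conj}

Frankl \cite{Frankl} obtained the upper bound $\binom md+\binom m{d-3}+\binom m{d-6}+\cdots$, which settles $d\leq2$, and Anstee and Sali \cite{AS} settled $d=3$. For uniform families the conjectured bound is due to Frankl and Pach \cite{FP84}, and the cases of equality were determined by Zhao and Ge \cite{ZG}. Heged\H{u}s and R\'onyai \cite{HR} extended the bound to families whose characteristic vectors satisfy a linear equation with positive coefficients. The strongest result for general antichains is a recent theorem of Ge, Wang, Xu and Zhang, proved by averaging over restrictions and counting ballot sets.

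\begin{thm}[\cite{GWXZ}]\label{large}
Conjecture \ref{conj} holds when $d\geq3$ and $m\geq d^{10}2^{5d-10}$. In this range, equality holds only for $\binom{[m]}d$ and $\binom{[m]}{m-d}$.
\end{thm}

Our main result proves Conjecture \ref{conj} in its whole range and identifies the extremal families.

\begin{thm}\label{main}
Let $d\geq1$ and $m\geq2d$, and let $\F\subseteq2^{[m]}$ be an antichain of VC-dimension at most $d$. Then
\[|\F|\leq\binom md,\]
with equality if and only if $\F=\binom{[m]}d$ or $\F=\binom{[m]}{m-d}$.
\end{thm}

We deduce this from a second result, an inequality that holds for every antichain regardless of its VC-dimension. Write $x^+=\max\{x,0\}$, and let
\[\D(\F)=\{B\subseteq[m]\colon B\subsetneq A\text{ for some }A\in\F\}.\]

\begin{thm}\label{weighted}
For every non-empty antichain $\F\subseteq2^{[m]}$ and every positive integer $q$,
\begin{equation}\label{eq:weighted}
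q|\F|\leq\sum_{T\in\sh(\F)}(q-|T|)^++\sum_{B\in\D(\F)}(m-q-|B|)^+.
\end{equation}
If $q\leq m-1$ and $\F$ is not a complete level, then the inequality is strict.
\end{thm}

The same inequality also controls the shattered sets of an antichain whose size lies on either side of $\binom md$. This is our third result.

\begin{thm}\label{counts}
Let $d\geq1$ and $m\geq2d$, and let $\F\subseteq2^{[m]}$ be a non-empty antichain.
\begin{enumerate}
\item[\textup{(i)}] If $m\geq2d+2$, then $\F$ shatters at least $\frac{m-d}{m-2d-1}\left(|\F|-\binom md\right)$ sets of size greater than $d$.
\item[\textup{(ii)}] If $\F$ has VC-dimension at most $d$, then it shatters all but at most $\frac{m-d+1}{m-2d+1}\left(\binom md-|\F|\right)$ sets of size $d$.
\end{enumerate}
\end{thm}

Our language of choices and implications comes from the work of Peaslee, Sali and Yan \cite{PSY} on multivalued forbidden configurations. They record which columns are missing on each triple of rows in what they call a \textit{choice}, turn the missing columns into implications, and count the columns obeying these implications by passing through a directed graph in order. Our argument loosely resembles these steps, with dimensions in the place of numbers of columns.

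Two further ingredients are borrowed. The linear relation given by a missing column (Lemma \ref{implication}) goes back to Frankl and Pach \cite{FP83}. Linear dependences in general position among the edges at each vertex of the hypercube were used by Morrison and Noel \cite{MN} to study weak saturation and bootstrap percolation; see also \cite{BBMR,HHQ}. The new step is to connect the two, by asking that the moment of a vector-valued weighting at $T$ lie in a subspace that grows with $T$.

Section \ref{prelim} sets up the two objects to be compared: valid weightings in Section \ref{choice}, and flows in Section \ref{flows}. Section \ref{proofweighted} contains the proof of Theorem \ref{weighted}, with the inequality in Section \ref{inequality} and its strict form in Section \ref{strict}. Theorem \ref{main} and Theorem \ref{counts} are derived in Section \ref{bounds}. Section \ref{closing} gives a multivalued version of Theorem \ref{main} and discusses two related conjectures that we do not settle.

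\section{Preliminaries}\label{prelim}
Throughout Sections \ref{prelim} and \ref{proofweighted}, we fix a non-empty antichain $\F\subseteq2^{[m]}$ and a positive integer $q$, and write $\D=\D(\F)$. Both $\D$ and $\D\cup\F$ are closed under taking subsets. Since $\F$ is an antichain,
\begin{equation}\label{eq:disjoint}
\D\cap\F=\emptyset.
\end{equation}
We abbreviate $B\cup\{i\}$ to $B+i$ and $B\setminus\{i\}$ to $B-i$.

For each $i\in[m]$, let $v_i=(1,i,i^2,\ldots,i^{q-1})\in\R^q$. By the Vandermonde determinant, any $q$ or fewer of these vectors are linearly independent. For $T\subseteq[m]$, let $V_T=\Span\{v_i\colon i\in T\}$, so that $V_\emptyset=\{0\}$. Then $V_T\subseteq V_S$ whenever $T\subseteq S$, and
\begin{equation}\label{eq:dim}
\dim V_T=\min\{|T|,q\}.
\end{equation}

\subsection{Choices and implications}\label{choice}
We first record why each unshattered set fails to be shattered.

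\begin{definition}
A \textit{choice} for $\F$ is a collection $\mathcal{B}=(B_S\colon S\subseteq[m],\ S\notin\sh(\F))$, where $B_S\subseteq S$ and no $A\in\F$ satisfies $A\cap S=B_S$.
\end{definition}

A choice exists by the definition of $\sh(\F)$, and we fix one. It places restrictions on the following objects.

\begin{definition}
A \textit{weighting} is a function $f\colon2^{[m]}\to\R^q$ that vanishes outside $\F$. Its \textit{moment} at $T\subseteq[m]$ is
\[\mu_f(T)=\sum_{A\supseteq T}f(A).\]
We say $f$ is \textit{valid at $T$} if $\mu_f(T)\in V_T$, and \textit{valid} if it is valid at every $T\subseteq[m]$. The vector space of valid weightings is denoted by $Z$.
\end{definition}

A weighting is recovered from its moments by inclusion--exclusion: for every $B\subseteq[m]$,
\begin{equation}\label{eq:mobius}
f(B)=\sum_{T\supseteq B}(-1)^{|T|-|B|}\mu_f(T).
\end{equation}
Each missing column now gives an implication.

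\begin{lemma}\label{implication}
Let $S\subseteq[m]$ with $S\notin\sh(\F)$. If a weighting $f$ is valid at every proper subset of $S$, then it is valid at $S$.
\end{lemma}
\begin{proof}
Exchanging the order of summation, we get
\[\sum_{B_S\subseteq T\subseteq S}(-1)^{|T|}\mu_f(T)=\sum_{A\in\F}f(A)\sum_{B_S\subseteq T\subseteq A\cap S}(-1)^{|T|}.\]
If $B_S\not\subseteq A$, the inner sum is empty. Otherwise $B_S$ is a proper subset of $A\cap S$, by the definition of a choice, and the inner sum is again $0$. So the left hand side vanishes, and $\mu_f(S)$ is a linear combination of the vectors $\mu_f(T)$ with $T\subsetneq S$. Each of these lies in $V_T\subseteq V_S$, and hence so does $\mu_f(S)$.
\end{proof}

\subsection{Flows}\label{flows}
Consider the directed graph on $2^{[m]}$ that has an edge from $B$ to $B+i$ whenever $i\notin B$. We denote this edge by $(B,i)$, and call $B$ its \textit{tail} and $B+i$ its \textit{head}. Given a real-valued function $g$ on the edges, we think of $(B,i)$ as carrying the vector $g(B,i)v_i$. The net amount arriving at a vertex $B$ is then
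\begin{equation}\label{eq:boundary}
\partial g(B)=\sum_{i\in B}g(B-i,i)v_i-\sum_{i\notin B}g(B,i)v_i.
\end{equation}

\begin{definition}
A \textit{flow} is a real-valued function $g$ on the edges such that
\begin{itemize}
\item $g(B,i)=0$ whenever $B\notin\D$, and
\item $\partial g(B)=0$ whenever $B\in\D$.
\end{itemize}
An \textit{escape edge} is an edge with its tail in $\D$ and its head outside $\D\cup\F$. A flow is \textit{sealed} if it vanishes on all escape edges. We write $W$ for the vector space of flows, and $W^*$ for the subspace of sealed flows.
\end{definition}

For example, let $m=3$, $q=2$ and $\F=\binom{[3]}2$. The values of a flow on the three edges leaving $\emptyset$ must form a linear dependence among $v_1,v_2,v_3$, so they are proportional to $(1,-2,1)$. The vector arriving at a singleton can then be divided between its two outgoing edges in exactly one way. Thus $\dim W=1$, and $W^*=W$ as there are no escape edges.

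\section{Proof of Theorem \ref{weighted}}\label{proofweighted}
The proof compares the dimensions of $Z$, $W^*$ and $W$. Section \ref{inequality} bounds $\dim Z$ from below, shows that $\dim Z\leq\dim W^*$, and bounds $\dim W$ from above. Section \ref{strict} shows that, for $q\leq m-1$, the spaces $W^*$ and $W$ can only coincide when $\F$ is a complete level.

\subsection{Counting dimensions}\label{inequality}
Because of the implications, validity only has to be imposed at the shattered sets.

\begin{lemma}\label{lower}
$\dim Z\geq q|\F|-\sum_{T\in\sh(\F)}(q-|T|)^+$.
\end{lemma}
\begin{proof}
Suppose $f$ is valid at every set in $\sh(\F)$. By Lemma \ref{implication} and induction on $|S|$, it is valid at every $S\subseteq[m]$. Hence $Z$ is the kernel of the linear map
\[f\longmapsto\big(\mu_f(T)+V_T\big)_{T\in\sh(\F)}\in\bigoplus_{T\in\sh(\F)}\R^q/V_T.\]
The space of weightings has dimension $q|\F|$, and $\dim(\R^q/V_T)=(q-|T|)^+$ by (\ref{eq:dim}). The lemma follows by rank--nullity.
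\end{proof}

Next we show that each valid weighting is delivered by a sealed flow. This is where we need $\F$ to be an antichain.

\begin{lemma}\label{transfer}
For every $f\in Z$ there exists $g\in W^*$ with $\partial g=f$. In particular, $\dim Z\leq\dim W^*$.
\end{lemma}
\begin{proof}
Since $f$ is valid, we can choose real numbers $c(T,i)$, for $i\in T\subseteq[m]$, such that
\[\mu_f(T)=\sum_{i\in T}c(T,i)v_i\qquad\text{for every }T\subseteq[m].\]
If $T\notin\D\cup\F$, then no member of $\F$ contains $T$, so $\mu_f(T)=0$. For such $T$ we take $c(T,i)=0$ for all $i\in T$. Now define, for every edge $(B,i)$,
\[g(B,i)=\sum_{T\supseteq B+i}(-1)^{|T|-|B|-1}c(T,i).\]
For every $B\subseteq[m]$, substituting into (\ref{eq:boundary}) and using (\ref{eq:mobius}) gives
\begin{align*}
\partial g(B)&=\sum_{i\in B}\sum_{T\supseteq B}(-1)^{|T|-|B|}c(T,i)v_i+\sum_{i\notin B}\sum_{T\supseteq B+i}(-1)^{|T|-|B|}c(T,i)v_i\\
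&=\sum_{T\supseteq B}(-1)^{|T|-|B|}\Bigg(\sum_{i\in B}c(T,i)v_i+\sum_{i\in T\setminus B}c(T,i)v_i\Bigg)\\
&=\sum_{T\supseteq B}(-1)^{|T|-|B|}\mu_f(T)=f(B).
\end{align*}

It remains to check that $g$ is a sealed flow. If $g(B,i)\neq0$, then $B+i\subseteq T$ for some $T\in\D\cup\F$, so $B+i\in\D\cup\F$ and $B\in\D$. Thus $g$ vanishes on edges with tail outside $\D$ and on escape edges. If $B\in\D$, then $B\notin\F$ by (\ref{eq:disjoint}), so $\partial g(B)=f(B)=0$. Therefore $g\in W^*$.

Since $\partial$ is linear and $Z\subseteq\partial(W^*)$, we conclude that $\dim Z\leq\dim W^*$.
\end{proof}

To bound the dimension of the space of flows, we visit the sets in $\D$ from the smallest to the largest, and count the freedom left at each one.

\begin{lemma}\label{upper}
$\dim W\leq\sum_{B\in\D}(m-q-|B|)^+$.
\end{lemma}
\begin{proof}
List the members of $\D$ as $D_1,\ldots,D_t$ in non-decreasing order of size. For $0\leq j\leq t$, let $W_j$ be the space of flows that vanish on all edges with tail in $\{D_1,\ldots,D_j\}$. Then $W_0=W$ and $W_t=\{0\}$.

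Let $j\in[t]$ and $g\in W_{j-1}$. The tail of an edge entering $D_j$ is a proper subset of $D_j$, so it is one of $D_1,\ldots,D_{j-1}$. Hence $g$ vanishes on all such edges, and the condition $\partial g(D_j)=0$ becomes
\[\sum_{i\notin D_j}g(D_j,i)v_i=0.\]
So the linear map $g\mapsto(g(D_j,i))_{i\notin D_j}$ sends $W_{j-1}$ into the space of linear dependences among the $m-|D_j|$ vectors $v_i$ with $i\notin D_j$. By (\ref{eq:dim}), that space has dimension $(m-|D_j|-q)^+$. The kernel of the map is $W_j$, so
\[\dim W_{j-1}-\dim W_j\leq(m-q-|D_j|)^+.\]
Summing over $j\in[t]$ proves the lemma.
\end{proof}

\subsection{Escape edges}\label{strict}
For the strict inequality, we find an escape edge and then a flow that uses it.

\begin{lemma}\label{level}
If there is no escape edge, then $\F$ is a complete level.
\end{lemma}
\begin{proof}
Let $A\in\F$, $i\in A$ and $j\notin A$, and put $A'=A-i+j$. As $A-i\in\D$ and $(A-i,j)$ is not an escape edge, we have $A'\in\D\cup\F$. Suppose $A'\in\D$. As $(A',i)$ is not an escape edge, its head $A+j$ lies in $\D\cup\F$. But then $A\in\D$, contradicting (\ref{eq:disjoint}). Thus $A'\in\F$.

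Every set of size $|A|$ can be reached from $A$ by such exchanges, so $\F$ contains $\binom{[m]}{|A|}$. Every set of a different size is comparable with a member of this level, so $\F$ contains nothing else.
\end{proof}

\begin{lemma}\label{leak}
If $q\leq m-1$ and there is an escape edge, then $\dim W^*<\dim W$.
\end{lemma}
\begin{proof}
Let $(B_0,i_0)$ be an escape edge. Choose $S\subseteq[m]$ of size $q+1$ with $i_0\in S$. There is a non-trivial dependence $\sum_{i\in S}\lambda_iv_i=0$, and every $\lambda_i$ is non-zero because any $q$ of the vectors are independent. For every edge $(B,i)$, let
\[h(B,i)=\begin{cases}(-1)^{|B|}\lambda_i&\text{if }i\in S\text{ and }B\setminus S=B_0\setminus S,\\0&\text{otherwise.}\end{cases}\]
If $B\setminus S\neq B_0\setminus S$, then $h$ vanishes on all edges entering or leaving $B$. If $B\setminus S=B_0\setminus S$, then
\[\partial h(B)=\sum_{i\in B\cap S}(-1)^{|B|-1}\lambda_iv_i-\sum_{i\in S\setminus B}(-1)^{|B|}\lambda_iv_i=(-1)^{|B|-1}\sum_{i\in S}\lambda_iv_i=0.\]
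So $\partial h(B)=0$ for all $B\subseteq[m]$.

Let $g$ agree with $h$ on the edges with tail in $\D$, and be $0$ on all other edges. If $B\in\D$, then every edge entering or leaving $B$ has its tail in $\D$, so $\partial g(B)=\partial h(B)=0$. Hence $g\in W$. However, $g(B_0,i_0)=\pm\lambda_{i_0}\neq0$, so $g\notin W^*$.
\end{proof}

Theorem \ref{weighted} follows by combining these five lemmas.

\begin{proof}[Proof of Theorem \ref{weighted}]
By Lemma \ref{lower}, Lemma \ref{transfer} and Lemma \ref{upper},
\[q|\F|-\sum_{T\in\sh(\F)}(q-|T|)^+\leq\dim Z\leq\dim W^*\leq\dim W\leq\sum_{B\in\D}(m-q-|B|)^+,\]
which is (\ref{eq:weighted}). If $q\leq m-1$ and $\F$ is not a complete level, then Lemma \ref{level} provides an escape edge, and the third inequality is strict by Lemma \ref{leak}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{counts}}\label{bounds}
Both theorems come from a suitable value of $q$. Since $(m-j)\binom mj=(j+1)\binom m{j+1}$, for every $0\leq k\leq m$ we have the telescoping sum
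\begin{equation}\label{eq:telescope}
\sum_{j=0}^k(m-2j)\binom mj=\sum_{j=0}^k\left((j+1)\binom m{j+1}-j\binom mj\right)=(m-k)\binom mk.
\end{equation}

\begin{prop}\label{special}
Let $d\geq1$ and $m\geq2d$, and let $\F\subseteq2^{[m]}$ be a non-empty antichain. Then
\begin{equation}\label{eq:special}
(m-d)|\F|\leq(m-d)\binom md+\sum_{\substack{T\in\sh(\F)\\|T|>d}}(m-d-|T|)^+,
\end{equation}
and the inequality is strict unless $\F$ is a complete level.
\end{prop}
\begin{proof}
Apply Theorem \ref{weighted} with $q=m-d$, noting that $d\leq q\leq m-1$. A set of size $j\leq d$ contributes at most $m-d-j$ to the first sum in (\ref{eq:weighted}), and at most $d-j$ to the second. By (\ref{eq:telescope}), all such sets together contribute at most
\[\sum_{j=0}^d(m-2j)\binom mj=(m-d)\binom md.\]
Sets of size greater than $d$ contribute nothing to the second sum, and their contribution to the first is the sum in (\ref{eq:special}). The statement on strictness is inherited from Theorem \ref{weighted}.
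\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\F$ is non-empty. No set of size greater than $d$ is shattered, so the sum in (\ref{eq:special}) is empty and $|\F|\leq\binom md$. If equality holds, then $\F=\binom{[m]}k$ for some $k$ by Proposition \ref{special}, and $\binom mk=\binom md$ forces $k\in\{d,m-d\}$.

Conversely, a set of size $d+1$ is contained in no member of $\binom{[m]}d$, and is disjoint from no member of $\binom{[m]}{m-d}$. So both levels are antichains of VC-dimension at most $d$, and both have size $\binom md$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counts}]
For (i), each term of the sum in (\ref{eq:special}) is at most $m-2d-1$, which gives the stated lower bound on the number of terms.

For (ii), let $u$ be the number of unshattered sets of size $d$, and apply (\ref{eq:weighted}) with $q=m-d+1$. A set of size $j\leq d-1$ contributes at most $(m-d+1-j)+(d-1-j)=m-2j$ to the right hand side. A shattered set of size $d$ contributes $m-2d+1$, and no other set contributes. By (\ref{eq:telescope}) and the identity $(m-d+1)\binom m{d-1}=d\binom md$,
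\begin{align*}
(m-d+1)|\F|&\leq d\binom md+(m-2d+1)\left(\binom md-u\right)\\
&=(m-d+1)\binom md-(m-2d+1)u.
\end{align*}
Solving for $u$ completes the proof.
\end{proof}

\section{Further results and open questions}\label{closing}
When $d=\lfloor m/2\rfloor$, every term of the sum in (\ref{eq:special}) is zero. So Proposition \ref{special} also contains Sperner's Theorem, together with its cases of equality.

Separating columns by their supports, as in \cite{DS,PSY}, extends Theorem \ref{main} to matrices with entries in $\{0,1,\ldots,r-1\}$. Call such a matrix a \textit{Sperner $r$-matrix} if its columns are distinct and none of them can be obtained from another by changing some $0$'s into $1$'s.

\begin{thm}\label{multi}
For $r\geq3$ and $d\geq1$, the maximum number of columns in an $m$-rowed Sperner $r$-matrix avoiding the configuration $K_{d+1}$ is
\[\sum_{j=0}^m\binom mj(r-2)^{m-j}\binom{j}{\min\{d,\lfloor j/2\rfloor\}}.\]
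\end{thm}
\begin{proof}
Group the columns by the set $X$ of rows in which they are $0$ or $1$, and by their entries outside $X$. There are $\binom mj(r-2)^{m-j}$ possible groups with $|X|=j$. Restricted to $X$, each group is an antichain of VC-dimension at most $d$. Its size is at most $\binom jd$ if $j\geq2d$ by Theorem \ref{main}, and at most $\binom j{\lfloor j/2\rfloor}$ otherwise by Sperner's Theorem. This gives the upper bound.

To attain it, take from each group with $|X|=j$ all columns with exactly $\min\{d,\lfloor j/2\rfloor\}$ entries equal to $1$. The result is a Sperner $r$-matrix, and it avoids $K_{d+1}$ because no column contains $d+1$ ones.
\end{proof}

Two extensions of Conjecture \ref{conj} are not resolved by our argument. The first, also due to Frankl, allows longer chains.

\begin{conj}[\cite{Frankl}]\label{chains}
Let $m+\ell\geq2d+2$. If $\F\subseteq2^{[m]}$ has VC-dimension at most $d$ and contains no chain of $\ell+1$ sets, then $|\F|\leq\sum_{j=d-\ell+1}^d\binom mj$.
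\end{conj}

Theorem \ref{main} covers $\ell=1$, and Friedl, Heged\H{u}s and R\'onyai \cite{FHR} proved the case in which $\F$ lies in $\ell$ consecutive levels. Lemma \ref{implication} uses only that $V_T$ grows with $T$, so one could try replacing $V_T$ by its $\ell$-th exterior power, and edges by $\ell$-dimensional subcubes. What we lack is a counterpart of Lemma \ref{upper}, since for $\ell\geq2$ a flow may continue past a member of $\F$.

The second extension is due to Zhao and Ge \cite{ZG}, who proved it for $d\leq2$. They conjecture that if $\F$ is an antichain of VC-dimension at most $d$ whose members all have more than $d$ elements, then at least $|\F|$ sets of size $d$ are contained in members of $\F$. Our proof gives every row the same weight, and it seems that this conjecture would require weights adapted to the local structure of $\F$.

\end{document}
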